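\documentclass[12pt, leqno]{article}
\usepackage{amsmath,amsthm,amssymb}
\allowdisplaybreaks[1]
\numberwithin{equation}{section}
\newtheorem{Thm}{Theorem}[section]
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Lemma}[Thm]{Lemma}
\newcommand{\R}{{\mathbb R}}
\newcommand{\N}{{\mathbb N}}
\newcommand{\Ss}{{\mathbb S}}
\newcommand{\A}{{\mathcal A}}
\newcommand{\B}{{\mathcal B}}
\newcommand{\E}{{\mathcal E}}
\newcommand{\F}{{\mathcal F}}
\newcommand{\Ri}{{\mathcal R}}
\newcommand{\ep}{\varepsilon}
\newcommand{\wto}{\rightharpoonup}
\newcommand{\ol}{\overline}

\title{\bf On existence of weak solutions to the compressible Navier-Stokes equations with an adiabatic exponent below $3/2$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\noindent Global weak solutions of the three-dimensional isentropic compressible Navier-Stokes equations with large data were obtained by Lions [Oxford Univ. Press, 1998] for adiabatic exponents $\gamma\ge 9/5$ and by Feireisl, Novotn\'y and Petzeltov\'a [J. Math. Fluid Mech., 2001] for $\gamma>3/2$. Below $3/2$ the energy bounds allow the kinetic energy to concentrate, and this has kept air, for which $\gamma=7/5$, outside the theory. We prove that finite energy weak solutions exist for every $\gamma>27/22=1.227\ldots$, for all data of finite energy, on any bounded domain with the no-slip condition. The proof rests on a new interior a priori bound: for every $\gamma>1$, the density of a finite energy weak solution belongs to $L^q_{loc}$ in space-time for all $q<\gamma/2+\sqrt{\gamma^2/4+\gamma/3}$. This is a viscous counterpart of Serre's compensated integrability. The viscous stress is handled by convex test functions with a bounded spatial Laplacian, which we construct through a finite difference obstacle problem.

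\medskip

\noindent{\bf Keywords:} compressible Navier-Stokes equations; finite energy weak solution; adiabatic exponent; compensated integrability; Monge-Amp\`ere equation

\medskip

\noindent{\bf AMS subject classifications:} 35Q30; 35D30; 76N10; 35J96
\end{abstract}

\section{Introduction}

This paper concerns the isentropic compressible Navier-Stokes equations
\begin{equation}\label{NS}
\left\{
\begin{array}{ll}
\rho_t+\nabla\cdot(\rho u)=0&\mbox{in $Q_T:=(0,T)\times\Omega$},\medskip\\
(\rho u)_t+\nabla\cdot(\rho u\otimes u)+\nabla p(\rho)=\nabla\cdot\Ss(u)+\rho f&\mbox{in $Q_T$},\medskip\\
\rho(0,\cdot)=\rho^0,\quad (\rho u)(0,\cdot)=\rho^0u^0&\mbox{in $\Omega$},\medskip\\
u=0&\mbox{on $\partial\Omega$},
\end{array}
\right.
\end{equation}
for a density $\rho\ge0$ and a velocity $u$. The set $\Omega\subset\R^3$ is bounded, open and connected, with no condition on its boundary, and $T>0$. The pressure and the viscous stress are
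$$p(\rho)=\rho^\gamma,\qquad \Ss(u)=\mu(\nabla u+\nabla u^{\top})+\mu'(\nabla\cdot u)I,$$
with constants $\gamma>1$, $\mu>0$ and $2\mu+3\mu'\ge0$. (A positive factor in front of $\rho^\gamma$ can be removed by rescaling $\rho$.) We put $\nu:=2\mu+\mu'>0$ and $H(\rho):=\rho^\gamma/(\gamma-1)$. The data are assumed to satisfy
$$f\in L^\infty(Q_T)^3,\qquad \rho^0\ge0,\qquad \E^0:=\int_\Omega\Big(\frac12\rho^0|u^0|^2+H(\rho^0)\Big)dx<\infty .$$
Functions on $\Omega$ are always extended by $0$ to $\R^3$. Let $\B$ be the set of all $b\in C^1([0,\infty))$ such that $b(0)=0$ and $b'(s)$ is constant for large $s$. It contains $b(s)=s$.

We say that $(\rho,u)$ is a {\it finite energy weak solution} of \eqref{NS} if
$$\rho\ge0,\qquad u\in L^2(0,T;H^1_0(\Omega)^3),\qquad \rho|u|^2+p(\rho)\in L^\infty(0,T;L^1(\Omega)),$$
and the following three conditions hold. First,
\begin{equation}\label{mass}
\int_{Q_T}\Big\{b(\rho)(\phi_t+u\cdot\nabla\phi)+\big(b(\rho)-\rho b'(\rho)\big)(\nabla\cdot u)\phi\Big\}+\int_\Omega b(\rho^0)\phi(0,\cdot)=0
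\end{equation}
for all $b\in\B$ and $\phi\in C^\infty_0([0,T)\times\R^3)$. Second,
\begin{equation}\label{momentum}
\int_{Q_T}\Big\{\rho u\cdot\varphi_t+\big(\rho u\otimes u+p(\rho)I-\Ss(u)\big):\nabla\varphi+\rho f\cdot\varphi\Big\}+\int_\Omega\rho^0u^0\cdot\varphi(0,\cdot)=0
\end{equation}
for all $\varphi\in C^\infty_0([0,T)\times\Omega)^3$. Third, for a.e. $t\in(0,T)$,
\begin{equation}\label{energy}
\int_\Omega\Big(\frac12\rho|u|^2+H(\rho)\Big)(t,\cdot)+\int_0^t\!\!\int_\Omega\Ss(u):\nabla u\le\E^0+\int_0^t\!\!\int_\Omega\rho f\cdot u .
\end{equation}
This is the compressible analogue of a Leray-Hopf weak solution. The continuity equation is imposed in the renormalized form, and no defect measure appears.

Such solutions were first constructed by Lions \cite{Lions} for $\gamma\ge9/5$. His proof combines the local bound $\rho\in L^{5\gamma/3-1}$ with a weak continuity property of the effective viscous flux $p(\rho)-\nu\nabla\cdot u$. Feireisl \cite{F01} showed how to proceed when the density is not square integrable, and Feireisl, Novotn\'y and Petzeltov\'a \cite{FNP} reached $\gamma>3/2$. The number $3/2$ comes from H\"older's inequality. The energy places $\rho$ in $L^\gamma$ and $u$ in $L^6$, so it makes $\rho|u|^2$ better than integrable only if $\gamma>3/2$. For smaller $\gamma$, a ball of radius $r$ with density $r^{-2}$ and speed $r^{-1/2}$ is compatible with all the energy bounds, and it carries kinetic energy of order one as $r\to0$. The range $\gamma>3/2$ includes monatomic gases, but excludes the diatomic value $7/5$ and the polyatomic value $4/3$.

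Smaller exponents have been reached in special situations: for data of small energy \cite{Hoff}, under spherical symmetry \cite{JZ}, for steady flows \cite{PW2}, and for viscosities that degenerate with the density \cite{VY}. In two dimensions the critical exponent is $\gamma=1$, which was treated in \cite{PW1}. Hu \cite{Hu1} estimated the Hausdorff dimension of the set where the kinetic energy may concentrate; see also \cite{Hu2}. Bresch and Jabin \cite{BJ} extended the theory to more general pressure laws and stresses, with larger exponents. To our knowledge, existence for \eqref{NS} with general data has not been proved for any $\gamma<3/2$.

The same threshold limits numerical analysis. Kuroki and Soga \cite{KS} obtained Leray-Hopf weak solutions from Chorin's scheme by a compactness argument, and they list compressible flows among the problems that call for an analysis of this kind, in which no exact solution is presupposed. For \eqref{NS}, Karper \cite{Karper} proved convergence of a scheme to weak solutions when $\gamma>3$, whereas for exponents such as $7/5$ numerical limits have been identified as measure-valued solutions \cite{FL}. Below $3/2$ the obstacle lies in the continuous problem, where compactness of the set of solutions has itself been unknown.

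In this paper we remove that obstacle for a range of exponents that contains $7/5$ and $4/3$. We prove that {\it for every $\gamma>27/22$, the problem \eqref{NS} has a finite energy weak solution, and such solutions are stable under weak limits} (Theorem \ref{main}). This follows from the a priori estimate (Theorem \ref{Lq}) that {\it for every $\gamma>1$, each finite energy weak solution satisfies}
\begin{equation}\label{qgamma}
\rho\in L^q_{loc}(Q_T)\quad\mbox{\it for all}\quad q<q_\gamma:=\frac\gamma2+\sqrt{\frac{\gamma^2}{4}+\frac\gamma3},
\end{equation}
{\it with bounds determined by the energy.} The number $q_\gamma$ is the positive root of $q=\gamma+q/(3q+1)$. Hence $q_\gamma>\gamma+1/4$, and $q_\gamma>3/2$ exactly when $\gamma>27/22$. For air, $q_\gamma=1.678\ldots$.

Our starting point is an idea of Serre \cite{Serre}. The space-time tensor
\begin{equation}\label{tensor}
A:=\begin{pmatrix}\rho&\rho u^\top\\ \rho u&\rho u\otimes u+pI\end{pmatrix}
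\end{equation}
is positive semi-definite, with $\det A=\rho p^3$. For the Euler equations it is divergence free. By testing it with convex solutions of a Monge-Amp\`ere equation, as in the Alexandrov-Bakelman-Pucci method, Serre bounded $\int\rho^{1/3}p$. With viscosity, a test function $\theta$ produces the extra term $\nu\int(\nabla\cdot u)\Delta\theta$. Convexity controls $\Delta\theta$ only as a measure, while $\nabla\cdot u$ is only in $L^2$, so the argument does not apply. We proceed as follows.
\begin{enumerate}
\item Given a small set $E$, the Monge-Amp\`ere equation yields a convex function of small size $\kappa$ whose Hessian is large on $E$. We replace it by the largest convex subsolution of an obstacle problem. The lower bound that we need on $E$ survives, and the spatial Laplacian becomes bounded. This gives $\int|\Delta\theta|^2\le C\kappa$.
\item We cover $E=\{\rho\ge\lambda\}$ by ellipsoids in which $E$ has the relative volume $1/p(\lambda)$, and use one test function in each of them. At this relative volume the viscous term can be absorbed, and \eqref{qgamma} follows.
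\item If $q_\gamma>3/2$, the momentum is compact in a negative Sobolev space that pairs with the velocity, so the convective term passes to the limit.
\item The method of Lions and Feireisl then gives strong convergence of the density.
\end{enumerate}
The new ideas are in the first two steps. The last two follow \cite{Lions,F01,FNP}; we prove them in full because the published statements assume $\gamma>3/2$.

Three comments on the scope of the result are in order.
\begin{itemize}
\item[(i)] Existence for $1<\gamma\le27/22$ is not proved here, and we do not claim that $27/22$ is optimal. Serre's inviscid exponent $\gamma+1/3$ would correspond to $\gamma>7/6$.
\item[(ii)] The bound \eqref{qgamma} is an interior one. This suffices for \eqref{momentum}, and it is the reason why no regularity of $\partial\Omega$ is needed.
\item[(iii)] By Theorem \ref{main}, any method that converges to finite energy weak solutions for the stiffened pressure of Section 3 yields a solution of \eqref{NS} in an iterated limit. We do not analyze a fully discrete scheme for the pressure $\rho^\gamma$ itself.
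\end{itemize}

Section 2 constructs the test functions. Section 3 sets up the approximate problem. Section 4 proves the $L^q$-estimate. Weak and strong convergence are treated in Sections 5 and 6, and Section 7 identifies the limit. The Appendix collects three standard tools.

\section{Convex test function with bounded Laplacian}

We write $z=(t,x)\in\R^4$. The symbols $D,D^2$ denote the gradient and the Hessian in $z$, while $\nabla,\Delta$ act on $x$ alone. Let $U_r\subset\R^4$ be the open ball of radius $r$ centered at $0$, let $e^1,e^2,e^3\in\R^4$ be the spatial unit vectors, and let $J:={\rm diag}(0,1,1,1)$.

Throughout this section, we fix a compact set $E\subset\ol{U_1}$ of positive measure, a number $d>0$, and a non-empty compact set $\A$ of symmetric $4\times4$ matrices, such that
\begin{equation}\label{setting}
a\ge J,\quad\det a\ge d\quad\mbox{for all $a\in\A$};\qquad \kappa:=\Big(\frac{|E|}{d}\Big)^{1/4}\le2 .
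\end{equation}
In this section $C,C_0$ are absolute constants. In particular, they do not depend on $E$, $d$ or $\A$.

\begin{Lemma}\label{MA}
There are an open set $O$ with $E\subset O\subset\ol O\subset U_2$ and a convex function $\theta_-:\R^4\to\R$, smooth in $U_2$, such that
\begin{gather*}
a:D^2\theta_-\ge4\quad\mbox{on $\ol O$ for all $a\in\A$},\\
\kappa|z|^2-C\kappa(1+|z|)\le\theta_-(z)\le\theta_+(z):=C_0\kappa(1+|z|^2)\quad\mbox{on $\R^4$}.
\end{gather*}
\end{Lemma}

\begin{proof}
Since $E$ is compact, there is a positive $F\in C^\infty(\ol{U_3})$ with $F>1/d$ on $E$ and $\int_{U_3}F\le2|E|/d=2\kappa^4$. Choose the neighborhood $O$ so small that $F\ge1/d$ on $\ol O$. By the theorem of Caffarelli, Nirenberg and Spruck \cite{CNS}, the problem
$$\det D^2w=F\quad\mbox{in $U_3$},\qquad w=0\quad\mbox{on $\partial U_3$}$$
has a convex solution $w\in C^\infty(\ol{U_3})$. If $|\xi|<\frac16\max|w|$, then $w(z)-\xi\cdot z$ has an interior minimum, so that $\xi\in Dw(U_3)$. Hence
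$$(\max|w|)^4\le C|Dw(U_3)|\le C\int_{U_3}F\le C\kappa^4 .$$
By convexity, $|Dw|\le C\kappa$ in $U_2$. Set
$$\theta_-(z):=\kappa|z|^2+\sup_{y\in U_2}\{w(y)+Dw(y)\cdot(z-y)\}.$$
This function is convex, obeys the stated bounds, and equals $w+\kappa|z|^2$ in $U_2$. On $\ol O$, the inequality between arithmetic and geometric means gives $a:D^2w\ge4(\det a\,\det D^2w)^{1/4}\ge4$.
\end{proof}

Lemma \ref{MA} gives no upper bound for $\Delta\theta_-$. We obtain one by passing to a maximal subsolution. To avoid questions of regularity, we work with monotone wide-stencil differences, of the kind used in \cite{Oberman}. We also use the familiar fact that upper bounds on second differences are inherited by convex envelopes (cf. \cite{ALL}).

\begin{Lemma}\label{cap}
There is a smooth convex function $\theta:\R^4\to\R$ such that
$$a:D^2\theta\ge1\ \mbox{ on $E$ for all $a\in\A$},\qquad 0\le\Delta\theta\le C\ \mbox{ on $\R^4$},\qquad|\theta|+|D\theta|\le C\kappa\ \mbox{ on $U_2$}.$$
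\end{Lemma}

\begin{proof}
For $a\in\A$, let $v^1,\ldots,v^7\in\R^4$ be the vectors $e^1,e^2,e^3$ followed by the four columns of $(a-J)^{1/2}$. They depend continuously on $a$, and $\sum_iv^i\otimes v^i=a$. For $h>0$, define
\begin{gather*}
\partial^h_v\theta(z):=\frac{\theta(z+hv)+\theta(z-hv)-2\theta(z)}{h^2},\qquad L^h_a:=\sum_{i=1}^7\partial^h_{v^i},\qquad\Delta^h:=\sum_{i=1}^3\partial^h_{e^i},\\
M^h_a\theta(z):=\frac1{14}\Big\{\sum_{i=1}^7\big(\theta(z+hv^i)+\theta(z-hv^i)\big)-h^2\Big\}.
\end{gather*}
The operator $M_a^h$ preserves order, and $M^h_a\theta-\theta=\frac{h^2}{14}(L^h_a\theta-1)$. For convex $\theta$, all second differences are non-negative, and so
\begin{equation}\label{order}
0\le\Delta^h\theta\le L^h_a\theta .
\end{equation}

Let $\F_h$ be the set of convex functions $\theta:\R^4\to\R$ such that
$$\theta\le\theta_+\ \mbox{ on $\R^4$},\qquad\theta\le M^h_a\theta\ \mbox{ on $\ol O$ for all $a\in\A$}.$$
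By Lemma \ref{MA} and the compactness of $\ol O\times\A$, we have $\theta_-\in\F_h$ for all small $h$. Let $\theta_h$ be the pointwise supremum of $\F_h$. It is convex, and $\theta_-\le\theta_h\le\theta_+$. Each $\theta\in\F_h$ satisfies $\theta\le M^h_a\theta\le M^h_a\theta_h$ on $\ol O$. Therefore $\theta_h\in\F_h$.

We claim that
\begin{equation}\label{claim}
\Delta^h\theta_h\le\max\{1,6C_0\kappa\}\quad\mbox{on $\R^4$}.
\end{equation}
Define
$$\Theta:=\min\Big\{\theta_+,\ \min_{a\in\A}M^h_a\theta_h\Big\}\ \mbox{ on $\ol O$},\qquad\Theta:=\theta_+\ \mbox{ on $\R^4\setminus\ol O$}.$$
This function is lower semi-continuous, and $\Theta\ge\theta_h$. Its convex envelope $\tilde\theta$ satisfies $\theta_h\le\tilde\theta\le\theta_+$. On $\ol O$ we have $\tilde\theta\le\Theta\le M^h_a\theta_h\le M^h_a\tilde\theta$. Thus $\tilde\theta\in\F_h$, which forces $\tilde\theta=\theta_h$.

First let $y$ be a point with $\theta_h(y)=\Theta(y)$. There are two cases. If $\theta_h(y)=\theta_+(y)$, then $\theta_h\le\theta_+$ gives $\Delta^h\theta_h(y)\le\Delta^h\theta_+(y)=6C_0\kappa$. Otherwise $\theta_h(y)=M^h_a\theta_h(y)$ for some $a\in\A$. Then $L^h_a\theta_h(y)=1$, and \eqref{order} gives $\Delta^h\theta_h(y)\le1$. So \eqref{claim} holds at $y$.

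Now let $z$ be arbitrary. The function $\Theta$ is lower semi-continuous and grows superlinearly, because $\Theta\ge\theta_-$. Its convex envelope is therefore attained (see \cite[Chapter IX]{ET}): there are finitely many points $y_j$ and weights $s_j>0$ with
$$\sum_js_j=1,\qquad\sum_js_jy_j=z,\qquad\theta_h(z)=\sum_js_j\Theta(y_j).$$
Since $\Theta\ge\theta_h$ and $\theta_h$ is convex, it follows that $\theta_h(y_j)=\Theta(y_j)$ for each $j$, and that $\theta_h(z)=\sum_js_j\theta_h(y_j)$. Convexity also gives $\theta_h(z\pm he^i)\le\sum_js_j\theta_h(y_j\pm he^i)$. Hence $\Delta^h\theta_h(z)\le\sum_js_j\Delta^h\theta_h(y_j)$, and \eqref{claim} is proved.

The convex functions $\theta_h$ lie between $\theta_-$ and $\theta_+$. Along a sequence $h\to0$, they converge locally uniformly to a convex function $\theta_0$ between the same bounds. In particular $|\theta_0|+|D\theta_0|\le C\kappa$ a.e. in $U_3$. The inequalities $L^h_a\theta_h\ge1$ on $O$ and \eqref{claim} pass to the limit in the sense of distributions. They give $a:D^2\theta_0\ge1$ in $O$ for each $a\in\A$, and $\Delta\theta_0\le C$ in $\R^4$. These inequalities have constant coefficients, so a mollification $\theta$ of $\theta_0$ at a sufficiently small scale has all the required properties.
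\end{proof}

\begin{Thm}\label{test}
Under \eqref{setting}, there is $\psi\in C^\infty_0(U_2)$ such that
\begin{gather}
a:D^2\psi\ge1\quad\mbox{on $E$ for all $a\in\A$},\label{t1}\\
D^2\psi\ge-C\kappa I,\quad|D\psi|\le C\kappa\quad\mbox{on $U_2$},\label{t2}\\
\int_{U_2}|\Delta\psi|^2\le C\kappa.\label{t3}
\end{gather}
\end{Thm}

\begin{proof}
Fix $\zeta\in C^\infty_0(U_2)$ with $0\le\zeta\le1$ and $\zeta=1$ on $U_{3/2}$. Set $\psi:=\zeta\theta$, with $\theta$ from Lemma \ref{cap}. Then $|D\psi|\le C\kappa$ and $|D^2\psi-\zeta D^2\theta|\le C\kappa$, and $\psi=\theta$ near $E$. This proves \eqref{t1} and \eqref{t2}. Since $0\le\zeta\Delta\theta\le C$ and $\kappa\le2$,
$$\int|\Delta\psi|^2\le C\int\zeta\Delta\theta+C\kappa^2=C\int\theta\Delta\zeta+C\kappa^2\le C\kappa .$$
\end{proof}

\section{Approximate problem}

As in \cite{FNP}, we stiffen the pressure. Put $\beta:=\gamma+4$ and, for $\delta\in[0,1]$,
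$$p_\delta(\rho):=\rho^\gamma+\delta\rho^\beta,\qquad H_\delta(\rho):=\frac{\rho^\gamma}{\gamma-1}+\frac{\delta\rho^\beta}{\beta-1}.$$
A {\it $\delta$-solution on $\Omega'\subset\Omega$} is a finite energy weak solution in the sense of Section 1 with $(\Omega,p,H)$ replaced by $(\Omega',p_\delta,H_\delta)$. For $\delta>0$, the function $p_\delta$ is increasing and $C^1$, and $p_\delta'(\rho)$ is comparable to $\rho^{\beta-1}$ for large $\rho$. The existence theory for general pressure laws with growth exponent above $3/2$ therefore applies (\cite[Theorem 7.2]{F04}; see also \cite{F02}).

\begin{Prop}\label{known}
Let $\Omega'\subset\Omega$ be a smooth bounded domain and $\delta>0$. For initial data with a bounded non-negative density and finite kinetic energy, there is a $\delta$-solution on $\Omega'$.
\end{Prop}

\noindent{\bf Definition.} {\it An approximating sequence is a sequence of $\delta_k$-solutions $(\rho_k,u_k)$ on open sets $\Omega_k$ increasing to $\Omega$, where $\delta_k\to0$, whose data $(\rho^0_k,u^0_k)$ and initial energies $\E^0_k$ satisfy}
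$$\rho^0_k\to\rho^0,\quad\rho^0_ku^0_k\to\rho^0u^0\quad\mbox{\it in }L^1(\Omega),\qquad\E^0_k\to\E^0 .$$
The choice $\delta_k=0$, $\Omega_k=\Omega$ is allowed. Thus the results below apply also to sequences of exact solutions.

\begin{Thm}\label{approx}
For each $\gamma>1$, an approximating sequence exists. For every approximating sequence there is $M>0$ such that each member $(\rho,u,\delta)=(\rho_k,u_k,\delta_k)$ satisfies
\begin{equation}\label{M}
\mathop{\rm ess\,sup}_{0<t<T}\int_\Omega\big(\rho+\rho|u|^2+p_\delta(\rho)\big)(t,\cdot)+\int_{Q_T}\big(|u|^2+|\nabla u|^2\big)\le M .
\end{equation}
\end{Thm}

\begin{proof}
Take smooth domains $\Omega_k$ increasing to $\Omega$. Let $\rho^0_k:=\min\{\rho^0,k\}$ and $u^0_k:=u^0$ on $\Omega_k$, and let $\delta_k:=k^{-\beta-1}$. Then $\delta_k\int(\rho^0_k)^\beta\le|\Omega|/k$, and the data converge as required by dominated convergence. Proposition \ref{known} provides the solutions.

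For $u\in H^1_0(\Omega)^3$ we have $\int\Ss(u):\nabla u\ge\mu\int|\nabla u|^2$. Also $2\rho|u|\le1+\rho^\gamma+\rho|u|^2$. Hence \eqref{M} follows from \eqref{energy} and the inequalities of Gronwall and Poincar\'e.
\end{proof}

\section{$L^q$-estimate}

In this section $\gamma>1$ and $\delta\in[0,1]$ are arbitrary, and $(\rho,u)$ is a $\delta$-solution on an open set $\Omega'\subset\Omega$ satisfying \eqref{M}. Put $Q':=(0,T)\times\Omega'$ and, for $r\in(0,1]$,
$$Q'_r:=\{z\in Q'\,|\,{\rm dist}(z,\R^4\setminus Q')\ge r\}.$$
Constants may depend on $\gamma,\nu,T,\|f\|_{L^\infty},M$ and on the numbers $q,r,M'$ in the statements. They do not depend on $\delta$, $\Omega'$ or the solution.

Let $A$ be the tensor \eqref{tensor} with $p=p_\delta(\rho)$. Then
\begin{equation}\label{algebra}
A=\rho\,(1,u)\otimes(1,u)+p_\delta(\rho)J\ \ge\ p_\delta(\rho)J,\qquad\det A=\rho\,p_\delta(\rho)^3 .
\end{equation}
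Given $\phi\in C^\infty_0(Q')$, we test \eqref{mass} for $b(s)=s$ with $\phi_t$, test \eqref{momentum} with $\nabla\phi$, and add the results. Since $\int\Ss(u):\nabla^2\phi=\nu\int(\nabla\cdot u)\Delta\phi$, we get
\begin{equation}\label{virial}
\int_{Q'}A:D^2\phi=\nu\int_{Q'}(\nabla\cdot u)\Delta\phi-\int_{Q'}\rho f\cdot\nabla\phi .
\end{equation}
Only \eqref{M} and \eqref{virial} are used below.

\begin{Lemma}\label{level}
Let $1\le q<\infty$ and $r\in(0,1/2]$, and suppose that $\|\rho\|_{L^q(Q'_r)}\le M'$. Then
$$p_\delta(\lambda)\,\big|Q'_{2r}\cap\{\rho\ge\lambda\}\big|\le C\lambda^{-\frac q{3q+1}}\quad\mbox{for all $\lambda\ge2$}.$$
\end{Lemma}

\begin{proof}
Write $\Pi:=p_\delta(\lambda)>1$, and let $P_\ast$ be the left hand side. We may assume $P_\ast>0$. By \eqref{M}, $P_\ast\le MT$. Put $P_0:=(r/2)^8$. Choose a compact set $E\subset Q'_{2r}\cap\{\rho\ge\lambda\}$ on which $\rho$ and $u$ are bounded and for which $P:=\Pi|E|$ satisfies
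$$\frac12\min\{P_\ast,P_0\}\le P\le P_0 .$$
Then $P_\ast\le CP$, so it is enough to estimate $P$.

\medskip

{\it Step 1: covering.} Define
$$\sigma:=P^{\frac{q-1}{2q}}\in[P^{1/2},1],\qquad\Sigma:={\rm diag}(\sigma^{-1},1,1,1),\qquad B(z,\ell):=\{y\,|\,|\Sigma(y-z)|<\ell\}.$$
We have $|B(z,\ell)|=\omega\sigma\ell^4$, where $\omega:=|U_1|=\pi^2/2$. Let $z\in E$ be a density point of $E$. The continuous function
$$\ell\mapsto\frac{\Pi\,|E\cap B(z,\ell)|}{|B(z,\ell)|}$$
tends to $\Pi>1$ as $\ell\to0$ and to $0$ as $\ell\to\infty$. Let $\ell(z)$ be the largest $\ell$ at which it equals $1$; for larger $\ell$ it is less than $1$. From $\omega\sigma\ell(z)^4\le P$ we get $\ell(z)^4\le P^{1/2}$, so that $2\ell(z)\le r$. Since $\sigma\le1$, it follows that $B(z,2\ell(z))\subset Q'_r$.

Apply Vitali's covering lemma, for the norm $|\Sigma\,\cdot\,|$, to the sets $B(z,2\ell(z))$. We obtain at most countably many $B_i=B(z_i,\ell_i)$, $\ell_i=\ell(z_i)$, such that the concentric dilates $2B_i$ are disjoint and the sets $10B_i$ cover almost all of $E$. By the choice of $\ell_i$,
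\begin{equation}\label{cover}
\sum_i|B_i|=\sum_i\Pi|E\cap B_i|\le P\le\sum_i\Pi|E\cap10B_i|\le10^4\sum_i|B_i| .
\end{equation}

{\it Step 2: estimate in one ellipsoid.} Fix $i$ and let $Z(z):=\Sigma(z-z_i)/\ell_i$. This map sends $B_i$ onto $U_1$ and $2B_i$ onto $U_2$. The compact set $Z(E\cap\ol{B_i})$ has measure $\omega/\Pi$. Let $\A$ be the closure of the bounded set $\{\Pi^{-1}\Sigma A(z)\Sigma\,|\,z\in E\}$. On $E$ we have $\rho\ge\lambda$ and $p_\delta(\rho)\ge\Pi$. Hence, by \eqref{algebra},
$$a\ge J,\qquad\det a\ge d:=\frac{\lambda}{\sigma^2\Pi}\qquad\mbox{for all $a\in\A$}.$$
Thus \eqref{setting} holds for the set $Z(E\cap\ol{B_i})$, with
\begin{equation}\label{kappa}
\kappa=\Big(\frac{\omega\sigma^2}{\lambda}\Big)^{1/4}\le2 ,
\end{equation}
which is independent of $i$. Let $\psi$ be given by Theorem \ref{test}, and put $\phi:=\ell_i^2\,\psi\circ Z\in C^\infty_0(2B_i)$. Then
$$A:D^2\phi=(\Sigma A\Sigma):(D^2\psi)\circ Z,\qquad\Delta\phi=(\Delta\psi)\circ Z,\qquad|\nabla\phi|\le C\kappa .$$
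The matrix $\Sigma A\Sigma$ is positive semi-definite, and its trace is
$$e:=\sigma^{-2}\rho+\rho|u|^2+3p_\delta(\rho)\ \ge\ \rho.$$
By \eqref{t1}, $A:D^2\phi\ge\Pi$ on $E\cap B_i$. By \eqref{t2}, $A:D^2\phi\ge-C\kappa e$ on the rest of $2B_i$. By \eqref{t3}, $\int|\Delta\phi|^2\le C\kappa|B_i|$. Inserting these bounds into \eqref{virial}, we find
$$|B_i|=\Pi|E\cap B_i|\le C\kappa\int_{2B_i}e+C\Big(\kappa|B_i|\int_{2B_i}|\nabla u|^2\Big)^{1/2}.$$
Young's inequality absorbs the factor $|B_i|$ on the right, and we arrive at
\begin{equation}\label{local}
|B_i|\le C\kappa\int_{2B_i}\big(\sigma^{-2}\rho+\rho|u|^2+p_\delta(\rho)+|\nabla u|^2\big).
\end{equation}

{\it Step 3: summation.} The disjoint union $N:=\bigcup_i2B_i$ lies in $Q'_r$, and $|N|\le16P$ by \eqref{cover}. By H\"older's inequality and the definition of $\sigma$,
$$\sigma^{-2}\int_N\rho\le\sigma^{-2}M'(16P)^{1-1/q}\le16M' .$$
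We sum \eqref{local} over $i$ and use \eqref{cover} and \eqref{M}. This gives $P\le C\kappa$. By \eqref{kappa}, $P^4\le C\lambda^{-1}P^{1-1/q}$, that is, $P^{3+1/q}\le C\lambda^{-1}$.
\end{proof}

\begin{Thm}\label{Lq}
Let $\gamma>1$, and let $q_\gamma$ be given by \eqref{qgamma}. For each $q\in[\gamma,q_\gamma)$ and $r\in(0,1]$,
\begin{equation}\label{Lq-est}
\int_{Q'_r}\big(\rho^q+\delta\rho^{\beta+q-\gamma}\big)\le C .
\end{equation}
\end{Thm}

\begin{proof}
Put $G(s):=\gamma+s/(3s+1)$. Suppose that $\rho$ is bounded in $L^s(Q'_{r/2})$ for some $s\ge1$, and let $\gamma\le q<G(s)$. On $\{2^j\le\rho<2^{j+1}\}$ we have $p_\delta(\rho)\le2^\beta p_\delta(2^j)$. Hence \eqref{M} and Lemma \ref{level} give
$$\int_{Q'_r}p_\delta(\rho)\rho^{q-\gamma}\le C+C\sum_{j=1}^\infty2^{j(q-\gamma)}\,2^{-\frac{js}{3s+1}}\le C,$$
which is \eqref{Lq-est} for this $q$.

By \eqref{M}, we can start with $s=1$. The function $G$ is continuous and increasing, $G(s)>s$ on $[1,q_\gamma)$, and $G(q_\gamma)=q_\gamma$. Therefore each $q<q_\gamma$ is reached in a finite number $n$ of steps, starting from $Q'_{2^{-n}r}$.
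\end{proof}

\section{Weak convergence}

For the rest of the paper we assume
$$\gamma>\frac{27}{22},$$
and we fix $q$ with $\max\{\gamma,3/2\}<q<q_\gamma$. Note that $\gamma>6/5$. Let $(\rho_k,u_k)$ be an approximating sequence, and put $m_k:=\rho_ku_k$ and $p_k:=p_{\delta_k}(\rho_k)$. A compact subset of $Q_T$ stays at a fixed positive distance from the complement of $(0,T)\times\Omega_k$ for all large $k$. Theorem \ref{Lq} thus applies on it uniformly in $k$, and local bounds below are meant for such $k$.

We pass to subsequences without relabeling. A bar denotes a weak limit in $L^1_{loc}(Q_T)$; for instance, $\rho_k^\gamma\wto\ol{\rho^\gamma}$. A {\it cylinder} is a set $(t_1,t_2)\times U$, with $U$ a ball, whose closure lies in $Q_T$.

\begin{Thm}\label{weak}
There are a subsequence, a pair $(\rho,u)$ and a number $s_0>1$ such that
\begin{align}
&\rho_k\wto\rho\quad\mbox{weakly-$\ast$ in $L^\infty(0,T;L^\gamma(\Omega))$},\qquad u_k\wto u\quad\mbox{in $L^2(0,T;H^1_0(\Omega)^3)$},\label{w1}\\
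&m_k\wto\rho u\quad\mbox{weakly-$\ast$ in $L^\infty(0,T;L^{\frac{2\gamma}{\gamma+1}}(\Omega)^3)$},\label{w2}\\
&m_k\otimes u_k\wto\rho u\otimes u,\qquad p_k\wto\ol{\rho^\gamma}\qquad\mbox{in $L^{s_0}_{loc}(Q_T)$}.\label{w3}
\end{align}
Moreover, $\delta_k\rho_k^\beta\to0$ in $L^{s_0}_{loc}(Q_T)$, and on each cylinder
\begin{equation}\label{w4}
\mbox{$m_k$ is bounded in $L^{2q}_tL^{\frac{2q}{q+1}}_x$,\qquad$\partial_tm_k$ is bounded in $L^2_tH^{-3}_x$}.
\end{equation}
The limit satisfies \eqref{mass} with $b(s)=s$, and
\begin{equation}\label{limit}
(\rho u)_t+\nabla\cdot(\rho u\otimes u)+\nabla\ol{\rho^\gamma}=\nabla\cdot\Ss(u)+\rho f\quad\mbox{in ${\mathcal D}'(Q_T)$}.
\end{equation}
\end{Thm}

\begin{proof}
The bound \eqref{M} gives \eqref{w1}. Write $m_k=\sqrt{\rho_k}\,(\sqrt{\rho_k}u_k)$. The second factor is bounded in $L^\infty_tL^2_x$. The first is bounded in $L^\infty_tL^{2\gamma}_x$ and, by Theorem \ref{Lq}, in $L^{2q}_{loc}(Q_T)$. Hence $m_k$ is bounded in the spaces named in \eqref{w2} and \eqref{w4}. For a ball $U$ we have $H^3_0(U)\subset C^1(\ol U)$. The equations and \eqref{M} therefore bound $\partial_t\rho_k$ and $\partial_tm_k$ in $L^2_tH^{-3}_x$ on each cylinder.

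Since $\gamma>6/5$, Appendix (1) applies to the product $\rho_ku_k$ and proves \eqref{w2}. The inequality $q>3/2$ is equivalent to
\begin{equation}\label{65}
\frac{2q}{q+1}>\frac65 .
\end{equation}
Thus Appendix (1) applies to $m_k\otimes u_k$ as well, and gives convergence to $\rho u\otimes u$ in distributions. The sequence $u_k$ is bounded in $L^2_tL^6_x$, and we have $\frac1{2q}+\frac12<1$ and $\frac{q+1}{2q}+\frac16<1$. So $m_k\otimes u_k$ is bounded in $L^{s_0}_{loc}(Q_T)$ for $s_0>1$ close to $1$.

By Theorem \ref{Lq}, $\rho_k^\gamma$ is bounded in $L^{q/\gamma}_{loc}(Q_T)$. With $\ep:=(q-\gamma)/\beta$, the same theorem gives
$$\int_K(\delta_k\rho_k^\beta)^{1+\ep}\le C\delta_k^{\,\ep}\to0$$
for each compact $K\subset Q_T$. This completes the proof of \eqref{w3}. We can now pass to the limit in the continuity equation, and in the momentum equation with test functions from $C^\infty_0(Q_T)^3$.
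\end{proof}

\section{Strong convergence}

It remains to show that $\ol{\rho^\gamma}=\rho^\gamma$. Fix a concave non-decreasing function $\chi\in C^1([0,\infty))$ with $\chi(s)=s$ for $s\le1$ and $\chi(s)=2$ for $s\ge3$. For $n\in\N$, put
$$\chi_n(s):=n\chi(s/n),\qquad g_{n,k}:=\big(\chi_n(\rho_k)-\rho_k\chi_n'(\rho_k)\big)\nabla\cdot u_k .$$
By a diagonal argument, we may assume that all weak limits used below exist for every $n$. We write $\ol{\chi_n}$ and $\ol{g_n}$ for the limits of $\chi_n(\rho_k)$ and $g_{n,k}$. For fixed $n$, the sequence $g_{n,k}$ is bounded in $L^2$, and \eqref{mass} reads
\begin{equation}\label{trunc-k}
\partial_t\chi_n(\rho_k)+\nabla\cdot(\chi_n(\rho_k)u_k)=g_{n,k}\quad\mbox{in $(0,T)\times\R^3$}.
\end{equation}
The products $\chi_n(\rho_k)u_k$ are bounded in $L^2$ and vanish outside $Q_T$. By Appendix (1), their weak limit is $\ol{\chi_n}u$. Hence, in the weak sense,
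\begin{equation}\label{trunc}
\partial_t\ol{\chi_n}+\nabla\cdot(\ol{\chi_n}u)=\ol{g_n}\quad\mbox{in $(0,T)\times\R^3$},\qquad\ol{\chi_n}(0,\cdot)=\chi_n(\rho^0).
\end{equation}

We first verify Lions' identity for the effective viscous flux.

\begin{Lemma}\label{flux}
For each $n\in\N$, we have a.e. in $Q_T$
$$\ol{\rho^\gamma\chi_n(\rho)}-\ol{\rho^\gamma}\;\ol{\chi_n}=\nu W_n,\qquad\mbox{where}\quad W_n:=\ol{\chi_n(\rho)\nabla\cdot u}-\ol{\chi_n}\,\nabla\cdot u .$$
\end{Lemma}

\begin{proof}
Let $\Delta^{-1}$ be the inverse Laplacian on $\R^3$ and $\Ri_{ij}:=\partial_{x_i}\partial_{x_j}\Delta^{-1}$. Set
$$w_k:=\nabla\Delta^{-1}\chi_n(\rho_k),\qquad w:=\nabla\Delta^{-1}\ol{\chi_n}.$$
The functions $\chi_n(\rho_k)$ are uniformly bounded and vanish outside $\Omega$. So $w_k$ is bounded in $L^\infty$, and $\nabla w_k$ is bounded in $L^\infty_tL^s_x$ for all $s\in(1,\infty)$. By \eqref{trunc-k},
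$$\partial_tw_{k,i}=\partial_{x_i}\Delta^{-1}g_{n,k}-\sum_{j=1}^3\Ri_{ij}\big(\chi_n(\rho_k)u_{k,j}\big),$$
which is bounded in $L^2_tL^6_x$. By the Arzel\`a-Ascoli theorem, $w_k\to w$ locally uniformly.

Consider the material derivative $c_k:=\partial_tw_k+(u_k\cdot\nabla)w_k$. Its components are
$$c_{k,i}=\partial_{x_i}\Delta^{-1}g_{n,k}+\sum_{j=1}^3\Big\{u_{k,j}\Ri_{ij}\chi_n(\rho_k)-\Ri_{ij}\big(u_{k,j}\chi_n(\rho_k)\big)\Big\}.$$
By Appendix (2), $c_k$ is bounded in $L^2_tW^{1,s}_x$ on each cylinder, for all $s\in(1,2)$. We have $u_k\cdot\nabla w_{k,i}=\nabla\cdot(w_{k,i}u_k)-w_{k,i}\nabla\cdot u_k$, and $w_k$ converges locally uniformly. The weak limit of $c_k$ is therefore $c:=\partial_tw+(u\cdot\nabla)w$. From \eqref{w4}, \eqref{65} and Appendix (1), we conclude that
\begin{equation}\label{mc}
m_k\cdot c_k\to\rho u\cdot c\quad\mbox{in ${\mathcal D}'(Q_T)$}.
\end{equation}

Let $\zeta\in C^\infty_0(Q_T)$. Near the support of $\zeta$, we have $m_k\in L^2_tL^{6/5}_x$ and $m_k\otimes u_k,\,p_k\in L^{s_0}$. By mollification, $\zeta w_k$ is thus an admissible test function in the momentum equation for large $k$. This gives
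\begin{align*}
&\int\zeta\big\{p_k\chi_n(\rho_k)-\Ss(u_k):\nabla w_k\big\}\\
&\qquad=-\int\zeta\,m_k\cdot c_k-\int w_k\cdot\Big\{m_k\zeta_t+\big(m_k\otimes u_k+p_kI-\Ss(u_k)\big)\nabla\zeta+\zeta\rho_kf\Big\}.
\end{align*}
Testing \eqref{limit} with $\zeta w$ gives the same identity for the limit functions. The right hand sides converge, by \eqref{mc} and Theorem \ref{weak}. Hence
\begin{equation}\label{flux1}
\int\zeta\Big(\ol{\rho^\gamma\chi_n(\rho)}-\ol{\rho^\gamma}\;\ol{\chi_n}\Big)=\lim_{k\to\infty}\int\zeta\,\Ss(u_k):\nabla w_k-\int\zeta\,\Ss(u):\nabla w .
\end{equation}
The matrix $\nabla w_k$ is symmetric with trace $\chi_n(\rho_k)$. Two integrations by parts yield
$$\int\zeta\,\Ss(u_k):\nabla w_k=\nu\int\zeta\,\chi_n(\rho_k)\nabla\cdot u_k+2\mu\int w_k\cdot\Big\{(\nabla\cdot u_k)\nabla\zeta-\sum_{i=1}^3\zeta_{x_i}\nabla u_{k,i}\Big\},$$
and the same formula holds for $u$, $w$ and $\ol{\chi_n}$. The last integral converges to its counterpart for $(u,w)$. So the right hand side of \eqref{flux1} equals $\nu\int\zeta W_n$.
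\end{proof}

\begin{Thm}\label{strong}
The limit $(\rho,u)$ satisfies \eqref{mass} for all $b\in\B$, and $\rho_k\to\rho$ strongly in $L^1(Q_T)$.
\end{Thm}

\begin{proof}
We follow Feireisl \cite{F01}. All norms are taken over $Q_T$. The $L^\gamma$-bound of $\rho_k$ implies
\begin{equation}\label{L1}
\|\ol{\chi_n}-\rho\|_{L^1}+\|\chi_n(\rho)-\rho\|_{L^1}\le Cn^{1-\gamma}.
\end{equation}

{\it Step 1: size of the oscillations.} We show that
\begin{equation}\label{osc}
W_n\ge0,\qquad\omega_n:=\lim_{k\to\infty}\|\chi_n(\rho_k)-\chi_n(\rho)\|_{L^{\gamma+1}}\le C,
\end{equation}
with $C$ independent of $n$. Since $\chi_n$ is non-decreasing and $1$-Lipschitz,
$$|\chi_n(\rho_k)-\chi_n(\rho)|^{\gamma+1}\le(\rho_k^\gamma-\rho^\gamma)\big(\chi_n(\rho_k)-\chi_n(\rho)\big).$$
By Lemma \ref{flux}, the weak limit of the right hand side is
$$\nu W_n+\big(\ol{\rho^\gamma}-\rho^\gamma\big)\big(\ol{\chi_n}-\chi_n(\rho)\big).$$
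The last product is non-positive, because $s^\gamma$ is convex and $\chi_n$ is concave. Hence the weak limit of the left hand side is at most $\nu W_n$ a.e. in $Q_T$. In particular $W_n\ge0$. The left hand side is bounded uniformly in $k$, so we may integrate over all of $Q_T$:
$$\omega_n^{\gamma+1}\le\nu\int_{Q_T}W_n=\nu\lim_{k\to\infty}\int_{Q_T}\big(\chi_n(\rho_k)-\chi_n(\rho)\big)\nabla\cdot(u_k-u)\le C\omega_n .$$
This proves \eqref{osc}. By weak lower semi-continuity, $\|\ol{\chi_n}-\chi_n(\rho)\|_{L^{\gamma+1}}\le\omega_n$. Since $\gamma+1>2$, interpolation with \eqref{L1} gives
\begin{equation}\label{L2}
\|\ol{\chi_n}-\chi_n(\rho)\|_{L^2}\to0\quad\mbox{as $n\to\infty$}.
\end{equation}

{\it Step 2: renormalization of the limit.} We already have \eqref{mass} for linear $b$. It is thus enough to treat $b\in\B$ with $b'=0$ on some interval $[L,\infty)$. Appendix (3), applied to \eqref{trunc}, gives
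$$\partial_tb(\ol{\chi_n})+\nabla\cdot\big(b(\ol{\chi_n})u\big)=\big(b(\ol{\chi_n})-\ol{\chi_n}b'(\ol{\chi_n})\big)\nabla\cdot u+b'(\ol{\chi_n})\ol{g_n},$$
with the initial value $b(\chi_n(\rho^0))$. The functions $b(s)$ and $sb'(s)$ are bounded and continuous. By \eqref{L1}, we obtain \eqref{mass} as $n\to\infty$, provided that the last term tends to $0$ in $L^1$.

Let $n\ge2L$ and $S_{n,k}:=\{\rho_k>n,\ \ol{\chi_n}\le L\}$. On this set $\chi_n(\rho_k)-\ol{\chi_n}\ge n/2$. By Step 1, $\limsup_k\|\chi_n(\rho_k)-\ol{\chi_n}\|_{L^{\gamma+1}}\le2\omega_n\le C$. Hence $\limsup_k|S_{n,k}|\le Cn^{-\gamma-1}$. The function $g_{n,k}$ vanishes where $\rho_k\le n$, and $|g_{n,k}|\le2n|\nabla\cdot u_k|$. Therefore
$$\|b'(\ol{\chi_n})\ol{g_n}\|_{L^1}\le C\liminf_{k\to\infty}\int_{\{\ol{\chi_n}\le L\}}|g_{n,k}|\le Cn\limsup_{k\to\infty}|S_{n,k}|^{1/2}\le Cn^{\frac{1-\gamma}2}\to0 .$$

{\it Step 3: convergence of the density.} Put $\Lambda_n(s):=s\int_1^s\chi_n(y)y^{-2}dy$ and $\Lambda_n(0):=0$. Then $s\Lambda_n'-\Lambda_n=\chi_n$. We have $\Lambda_n(s)=s\log s$ for $s\le n$, and $0\le\Lambda_n(s)\le s\log s$ for $s\ge1$. The functions $b_\ep(s):=\Lambda_n(s+\ep)-\Lambda_n(\ep)$ belong to $\B$, and $b_\ep\to\Lambda_n$ and $sb_\ep'-b_\ep\to\chi_n$ uniformly as $\ep\to0$. So \eqref{mass} holds with $b=\Lambda_n$, both for $(\rho_k,u_k)$ and for $(\rho,u)$. By approximation we may take $\phi=T-t$ on $Q_T$, and we get
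$$\int_{Q_T}\Lambda_n(\rho_k)=T\int_\Omega\Lambda_n(\rho^0_k)-\int_{Q_T}(T-t)\chi_n(\rho_k)\nabla\cdot u_k ,$$
together with the same identity for $(\rho,u)$. The initial terms converge, since $\rho^0_k\to\rho^0$ in $L^1(\Omega)$ and $\Lambda_n$ is continuous with linear growth. Subtracting and using $W_n\ge0$, we find
\begin{align*}
\lim_{k\to\infty}\int_{Q_T}\big(\Lambda_n(\rho_k)-\Lambda_n(\rho)\big)&=-\int_{Q_T}(T-t)\Big\{W_n+\big(\ol{\chi_n}-\chi_n(\rho)\big)\nabla\cdot u\Big\}\\
&\le C\|\ol{\chi_n}-\chi_n(\rho)\|_{L^2}.
\end{align*}
Let $\Lambda(s):=s\log s$. By the $L^\gamma$-bound, $\|\Lambda_n(\rho_k)-\Lambda(\rho_k)\|_{L^1}\to0$ as $n\to\infty$ uniformly in $k$, and likewise for $\rho$. With \eqref{L2}, we obtain
$$\limsup_{k\to\infty}\int_{Q_T}\Lambda(\rho_k)\le\int_{Q_T}\Lambda(\rho).$$
Since $\Lambda''(s)=1/s$, we have (with $0/0:=0$)
$$\frac{(\rho_k-\rho)^2}{8(\rho_k+\rho)}\le\frac{\Lambda(\rho_k)+\Lambda(\rho)}2-\Lambda\Big(\frac{\rho_k+\rho}2\Big).$$
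The functional $\int\Lambda$ is weakly lower semi-continuous, so the integral of the right hand side tends to $0$. The Cauchy-Schwarz inequality now gives $\rho_k\to\rho$ in $L^1(Q_T)$.
\end{proof}

\section{Convergence to a finite energy weak solution}

\begin{Thm}\label{main}
Let $\gamma>27/22$, and let $\Omega\subset\R^3$ be a bounded connected open set. Let $T>0$, $f\in L^\infty(Q_T)^3$, and let $(\rho^0,u^0)$ satisfy $\rho^0\ge0$ and $\E^0<\infty$. Then \eqref{NS} has a finite energy weak solution. More precisely, every approximating sequence has a subsequence that converges to such a solution in the sense of Theorems \ref{weak} and \ref{strong}.
\end{Thm}

\begin{proof}
An approximating sequence exists by Theorem \ref{approx}. Take any such sequence, and let $(\rho,u)$ be the limit found in Sections 5 and 6. By Theorem \ref{strong}, it satisfies \eqref{mass}. The same theorem and the bound of $\rho_k$ in $L^q_{loc}(Q_T)$, $q>\gamma$, give $\ol{\rho^\gamma}=\rho^\gamma$.

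Next we prove \eqref{energy}. We multiply the energy inequality of $(\rho_k,u_k)$ by a non-negative $\eta\in C^\infty_0((0,T))$, integrate in $t$, and use $H_{\delta_k}\ge H$. The functions
$$(\rho,m)\mapsto|m|^2/\rho,\qquad\rho\mapsto H(\rho),\qquad\nabla u\mapsto\Ss(u):\nabla u$$
are non-negative, convex and lower semi-continuous, with the usual convention at $\rho=0$. Hence the left hand side is lower semi-continuous under \eqref{w1} and \eqref{w2}. On the right hand side, $\E^0_k\to\E^0$, and by \eqref{w2} the integrals $\int_0^t\int_\Omega m_k\cdot f$ converge boundedly to $\int_0^t\int_\Omega\rho u\cdot f$. Since $\eta$ is arbitrary, \eqref{energy} holds for a.e. $t$. In particular, $\rho|u|^2+\rho^\gamma\in L^\infty(0,T;L^1(\Omega))$.

Finally, let $\varphi\in C^\infty_0([0,T)\times\Omega)^3$. It is an admissible test function for $(\rho_k,u_k)$ when $k$ is large. The terms containing $\varphi_t$, $\Ss(u_k)$, $f$ and the initial data converge, by \eqref{w1}, \eqref{w2} and the definition of an approximating sequence. In the remaining term
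$$\int_{Q_T}(m_k\otimes u_k+p_kI):\nabla\varphi ,$$
the part over $\{t>\ep\}$ converges by \eqref{w3}. The part over $\{t<\ep\}$ is $O(\ep)$ uniformly in $k$ by \eqref{M}, and the same is true for the limit. Letting $k\to\infty$ and then $\ep\to0$, we obtain \eqref{momentum}.
\end{proof}

\section*{Appendix}

\noindent{\bf (1) Products of weakly convergent sequences.}

{\it Let $U\subset\R^3$ be a ball and $r>6/5$. Suppose that $y_k$ is bounded in $L^2(t_1,t_2;L^r(U))$, that $\partial_ty_k$ is bounded in $L^2(t_1,t_2;H^{-3}(U))$, and that $y_k\to y$ in distributions. Suppose also that $v_k\wto v$ in $L^2(t_1,t_2;W^{1,s}(U))$ for every $s\in(1,2)$. Then $y_kv_k\to yv$ in ${\mathcal D}'((t_1,t_2)\times U)$.}

\begin{proof}
The conjugate exponent $r'$ is less than $6$. Hence $W^{1,s}_0(U)$ is compactly embedded in $L^{r'}(U)$ for some $s<2$, and by duality $L^r(U)$ is compactly embedded in $W^{-1,s'}(U)\subset H^{-3}(U)$. The Aubin-Lions lemma \cite[Corollary 4]{Simon} gives $y_k\to y$ strongly in $L^2(t_1,t_2;W^{-1,s'}(U))$. For a test function $\zeta$, we have $\zeta v_k\wto\zeta v$ in $L^2(t_1,t_2;W^{1,s}_0(U))$, so the pairings converge.
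\end{proof}

\noindent{\bf (2) Commutator estimate} (Calder\'on \cite{Calderon}; see also \cite{CM}).

{\it Let $1<s<2$ and $1/s=1/2+1/r$. For $v\in H^1(\R^3)$ and $y\in L^r(\R^3)$,}
$$\big\|\nabla\big(v\,\Ri_{ij}y-\Ri_{ij}(vy)\big)\big\|_{L^s(\R^3)}\le C_s\|\nabla v\|_{L^2(\R^3)}\|y\|_{L^r(\R^3)} .$$

\noindent{\bf (3) Renormalization} (DiPerna and Lions \cite{DL}).

{\it Let $u\in L^2(0,T;H^1(\R^3)^3)$ and $g\in L^2((0,T)\times\R^3)$. Let $y\ge0$ be a bounded weak solution of $y_t+\nabla\cdot(yu)=g$ with a bounded initial value $y^0\ge0$. Then, for each $b\in C^1([0,\infty))$,
$$\partial_tb(y)+\nabla\cdot(b(y)u)=\big(b(y)-yb'(y)\big)\nabla\cdot u+b'(y)g$$
holds in the weak sense, with the initial value $b(y^0)$.}

\end{document}
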